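\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lr}{\longrightarrow}
\newcommand{\La}{\Lambda}
\newcommand{\Ker}{\operatorname{Ker}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title{The D(2) problem has no stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a virtually free group $G$ such that, for every finitely presented group $K$, Wall's D(2) problem has counterexamples with fundamental group $G\times K$ in every sufficiently large Euler characteristic. In particular the D(2) property can fail for an efficient group. The counterexamples come from stably free modules over $\Z[G]$ which are not generators.
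\end{abstract}

\maketitle

\section{Introduction}

The cellular chains on the universal cover of a finite 2--complex with fundamental group $\Gamma$ form an \emph{algebraic 2--complex}, that is, an exact sequence
$$0\lr M\lr F_2\lr F_1\lr F_0\lr \Z\lr 0$$
of $\Z[\Gamma]$ modules in which the $F_i$ are finitely generated and free. The Realisation Problem asks whether, up to chain homotopy equivalence, there are any others.

Its topological form is due to Wall \cite{Wall}. Call a finite connected CW complex $X$ of dimension at most three a \emph{D(2) complex} if $H_3(\widetilde X)=0$ and $H^3(X;N)=0$ for all coefficient modules $N$. Equivalently, $\partial_3\colon C_3(\widetilde X)\to C_2(\widetilde X)$ is split injective. A finitely presented group $\Gamma$ has the \emph{D(2) property} if every D(2) complex with fundamental group $\Gamma$ is homotopy equivalent to a finite 2--complex. By work of Johnson \cite{Johnson} and Mannan \cite{Mannan}, this holds exactly when every algebraic 2--complex over $\Gamma$ is realised.

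The standard way to establish the property is to use a cancellation theorem to dispose of all complexes of large Euler characteristic, and then to examine those at the bottom. Edwards \cite{Edwards} treated $C_n\times C_\infty$ in this way. For a finite group the first step is always available: by a theorem of Browning, a D(2) complex is homotopy equivalent to a 2--complex as soon as its Euler characteristic exceeds that of some presentation of the group (see \cite{Browning,Hambleton}).

Counterexamples to the D(2) problem were recently announced by OpenAI \cite{OpenAI}. Smaller ones were then given by Bartholdi, Bridson, Mikhailov and Nicholson \cite{BBMN}, using a criterion from \cite{OpenAI}, and by Ivanov \cite{Ivanov}. These also lie at the bottom. In every finite counterexample $X$ known to us, $\chi(X)$ is smaller than the Euler characteristic of any finite 2--complex with the same fundamental group, so the failure is a failure of the group to have a presentation with few enough relations. This leaves two questions. Is that the only way in which the D(2) property can fail? And does each group at least have a stable range, a bound on the Euler characteristic beyond which every algebraic 2--complex is realised?

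The answer to both is no. Let $E=\langle x\rangle\times\langle y\rangle\cong C_3\times C_3$, and let
$$g_1=x,\qquad g_2=y,\qquad g_3=xy,\qquad g_4=xy^{-1}$$
be generators of its four subgroups of order three. Let $\zeta$ generate a further copy of $C_3$, and put
$$\Delta=\bigl\langle\, E\times\langle\zeta\rangle,\ t_1,\dots,t_4 \bigm| t_i\zeta t_i^{-1}=\zeta,\ \ t_ig_it_i^{-1}=\zeta g_i\,\bigr\rangle,
\qquad G=A_5\times\Delta .$$
Then $G$ is the fundamental group of a finite graph of finite groups, and so is virtually free \cite{Serre}. We prove:

\begin{thmA}
Let $K$ be any finitely presented group and let $\Gamma=G\times K$. For every sufficiently large integer $n$ there is a D(2) complex $X_n$, with $\pi_1(X_n)=\Gamma$ and $\chi(X_n)=n$, which is not homotopy equivalent to any 2--complex, finite or infinite. Indeed, the module $\pi_2(X_n)$ is not the second homotopy module of any 2--complex with fundamental group $\Gamma$.
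\end{thmA}

Since $K$ is arbitrary, we may choose it so that nothing goes wrong with the number of relations. Recall that $\Gamma$ is \emph{efficient} if it has a presentation in which the number of relations minus the number of generators equals $d(H_2(\Gamma;\Z))-\operatorname{rank}H_1(\Gamma;\Z)$, where $d$ denotes the least number of generators.

\begin{thmB}
For all large $l$ the virtually free group $\Gamma=G\times C_3^{\,l}$ is efficient, and the least Euler characteristic of a D(2) complex with fundamental group $\Gamma$ is attained by a 2--complex. Nevertheless $\Gamma$ does not have the D(2) property.
\end{thmB}

The work of \cite{Edwards} rests on the fact that stably free modules over $\Z[C_n\times C_\infty]$ are free. Ours rests on an extreme failure of the corresponding statement.

\begin{thmC}
For every sufficiently large $n$ there is a stably free $\Z[G]$ module $P$ of rank $n$ which is not a generator. That is, no direct sum of copies of $P$ has a non-zero free summand.
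\end{thmC}

Over a finite group every non-zero finitely generated projective module is locally free, by a theorem of Swan \cite{Swan}, and hence is a generator. Non-free stably free modules of any given rank, over groups depending on the rank, were constructed by Nicholson \cite{Nicholson}.

Our obstruction to realisation is of the same kind as that in \cite{OpenAI}: the second homology of a 2--complex, with coefficients in a finite dimensional representation, cannot vanish if an element of finite order acts non-trivially. The dimension of this homology group is determined by the fundamental group and the Euler characteristic, so the criterion says nothing about $X_n$ or its finite covers. We apply it instead to an infinite cover, in characteristic two. The new point is that an infinite dimensional representation $W$ can satisfy $P\otimes_{\Z[\Gamma]}W=0$ for a stably free module $P$ of positive rank. Such modules raise the Euler characteristic without contributing to homology with coefficients in $W$.

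The proofs do not depend on \cite{OpenAI,BBMN,Ivanov}, or on any computer calculation. They say nothing about finite or torsion free fundamental groups.

\section{Preliminaries}

Write $\La=\Z[\Gamma]$. Chain modules, homotopy modules and projective modules are right modules, and coefficient modules are left modules. For a connected complex $Z$ with fundamental group $\Gamma$ and a coefficient module $N$ there is the exact sequence of Hopf:
\begin{equation}\label{hopf}
H_3(\Gamma;N)\lr \pi_2(Z)\otimes_\La N\lr H_2(Z;N)\lr H_2(\Gamma;N)\lr 0 .
\end{equation}
Also $H_i(Z;N)=H_i(\Gamma;N)$ for $i=0,1$. A central element of $\Gamma$ induces the identity on $H_*(\Gamma;N)$ \cite[III.8.1]{Brown}, and therefore:

\begin{lem}\label{central}
If $\zeta\in\Gamma$ is central and $1-\zeta$ acts invertibly on $N$, then $H_i(\Gamma;N)=0$ for all $i$.
\end{lem}

The only geometric input is the following.

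\begin{prop}\label{tower}
Let $Z$ be a connected 2--complex, possibly infinite, and let $V$ be a finite dimensional representation of $\pi_1(Z)$ over a field. If $H_2(Z;V)=0$, then every element of finite order in $\pi_1(Z)$ acts trivially on $V$.
\end{prop}

For complex characters this is \cite[Corollary 2.3]{OpenAI}, as quoted in \cite{BBMN}. Local systems of finite rank are discussed in \cite{Ivanov}. A proof by Howie's method of towers \cite{Howie} is given in the appendix.

The \emph{trace ideal} $\tau(P)$ of a finitely generated projective module $P$ is the sum of the images of all homomorphisms $P\to\La$. It is a two sided ideal, and $P$ is a generator if and only if $\tau(P)=\La$. We shall use three facts.
\begin{itemize}
\item[(i)] If $P\otimes_\La N=0$ then $\tau(P)N=0$. For if $h\colon P\to\La$, then $h(p)w$ is the image of $p\otimes w$ under $h\otimes1$.
\item[(ii)] A finitely generated module $C$ with $C=C\tau(P)$ is a quotient of $P^j$ for some $j$. For $C$ is spanned by the images of the maps $p\mapsto c\,h(p)$.
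\item[(iii)] For a prime $q$ we have $\tau(P[1/q])=\tau(P)[1/q]$, since $P$ is finitely presented.
\end{itemize}

Finally, we shall glue modules using a form of Quillen's patching argument \cite{Quillen}. This too is proved in the appendix.

\begin{lem}\label{split}
Every product of $N\times N$ elementary matrices over $\La[1/6]$ has the form $\theta_1\theta_2$, with $\theta_1\in GL_N(\La[1/3])$ and $\theta_2\in GL_N(\La[1/2])$.
\end{lem}

\section{Stably free modules over $G\times K$}

From now on $\Gamma=A_5\times\Delta\times K$. The element $\zeta$ is central in $\Gamma$.

We begin with the representation $W$. Let $\omega\in\F_4$ be a primitive cube root of unity. Identify $A_5$ with $SL_2(\F_4)$, and let $V=\F_4^2$ be its natural module. Let $\Omega$ be the set of pairs $(\lambda,j)$, where $j\in\mathbb N$ and $\lambda\colon E\to\F_4^*$ is a \emph{non-trivial} character. On the vector space $\F_4\Omega$ with basis $\Omega$, let $E$ act on $(\lambda,j)$ through $\lambda$, and let $\zeta$ act as the scalar $\omega$.

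For each $i$ and each $c\in\F_4^*$ the set
$$\Omega_{i,c}=\{(\lambda,j)\in\Omega\mid \lambda(g_i)=c\}$$
is countably infinite. We may therefore let $t_i$ act as a permutation of $\Omega$ which carries $\Omega_{i,c}$ onto $\Omega_{i,\,c\omega^{-1}}$ for each $c$. The relations of $\Delta$ are then satisfied. Letting $K$ act trivially, we obtain a $\Gamma$ module
$$W=V\otimes_{\F_4}\F_4\Omega .$$

\begin{prop}\label{obstruct}
If $Z$ is a connected 2--complex with fundamental group $\Gamma$, then $H_2(Z;W)\neq0$.
\end{prop}

\begin{proof}
The group $\Gamma$ permutes the two dimensional subspaces $V\otimes o$, for $o\in\Omega$. Fix $o$, let $H$ be the stabiliser of $V\otimes o$, and let $Z_H$ be the corresponding cover of $Z$. The induced module $\La\otimes_{\Z[H]}(V\otimes o)$ is a direct summand of $W$, so $H_2(Z_H;V\otimes o)$ is a direct summand of $H_2(Z;W)$. The element $\zeta$ lies in $H$, has order three, and acts on $V\otimes o$ as $\omega$. By Proposition \ref{tower}, $H_2(Z_H;V\otimes o)\ne0$.
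\end{proof}

We now look for a stably free module which vanishes on tensoring with $W$. We first find one over $\La[1/3]$, where subgroups of order three supply idempotents. For a finite 3--subgroup $S$ write
$$e_S=\frac1{|S|}\sum_{s\in S}s\ \in\La[1/3].$$
Fix $a\in A_5$ of order three, and put
$$f=e_{\langle a\rangle},\qquad \eta=(1-f)(1-e_{\langle\zeta\rangle}),\qquad \varepsilon=1-\eta .$$
These idempotents commute with $\Delta$. Each of $f$, $e_{\langle\zeta\rangle}$ and $e_E$ annihilates $W$: the eigenvalues of $a$ on $V$ are $\omega$ and $\omega^2$, the element $\zeta$ acts as $\omega$, and the trivial character of $E$ was omitted from $\Omega$. Hence $\varepsilon W=0$ also.

For an idempotent $e$ let $(e)$ denote the projective module $e\La[1/3]$, so that $(e)\otimes_\La W=eW$. Define
$$Q=(\varepsilon)\oplus(\eta e_E)^9 .$$

\begin{prop}\label{Q}
We have $Q\otimes_\La W=0$ and $Q\oplus\La[1/3]^3\cong\La[1/3]^4$.
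\end{prop}

\begin{proof}
The first statement follows from the remarks above. For the second, suppose that $S\cong C_3\times C_3$ and that $S_1,\dots,S_4$ are its subgroups of order three. Then
\begin{equation}\label{idem}
e_S,\quad e_{S_1}-e_S,\quad\dots,\quad e_{S_4}-e_S
\end{equation}
are orthogonal idempotents with sum $1$. Write $c_i=e_{\langle g_i\rangle}$. Taking $S=E$ in \eqref{idem} and multiplying by $\eta$ gives
\begin{equation}\label{first}
(\eta c_1)\oplus\dots\oplus(\eta c_4)\ \cong\ (\eta e_E)^3\oplus(\eta).
\end{equation}

Now take $S=\langle g_i,\zeta\rangle$. Since $\eta e_{\langle\zeta\rangle}=0$ and $\eta e_S=0$, we find that $\eta$ is the sum of the three orthogonal idempotents $\eta e_{\langle\zeta^jg_i\rangle}$, for $j=0,1,2$. These are permuted cyclically by conjugation by $t_i$, so
\begin{equation}\label{second}
(\eta c_i)^3\cong(\eta).
\end{equation}
Take three copies of \eqref{first} and substitute \eqref{second}. The result is
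$$(\eta)^4\cong(\eta e_E)^9\oplus(\eta)^3 .$$
Adding $(\varepsilon)^4$ to both sides completes the proof.
\end{proof}

Non-cancellation of this kind is familiar from the rings of Leavitt \cite{Leavitt} and Bergman \cite{Bergman}. The difficulty is to achieve it over $\Z$, and this is the purpose of the factor $A_5$. The idempotent $f$ annihilates $V$, but it annihilates no non-zero module once 2 is inverted. Non-solvability plays a similar role in the work of Akasaki \cite{Akasaki} and Linnell \cite{Linnell} on idempotent ideals.

\begin{lem}\label{full}
The two sided ideal of $\Z[1/6][A_5]$ generated by $f$ is the whole ring.
\end{lem}

\begin{proof}
All elements of order three in $A_5$ are conjugate, so in the quotient ring each such element $h$ satisfies $1+h+h^2=0$. Let $U$ be a Klein four group normalised by $a$. The four elements of $aU$ have order three, and their squares are the elements of $a^2U$. Summing over $h\in aU$ gives
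$$4+(a+a^2)\sum_{u\in U}u=0 .$$
Multiplying on the right by $1-u$ shows that $4(1-u)=0$, and so $u=1$ in the quotient, for each $u\in U$. As $A_5$ is simple, all of its elements map to $1$. Then $f$ maps to $1$, and the quotient is zero.
\end{proof}

\begin{prop}\label{free}
There is an integer $r_0\geq3$ such that $Q[1/2]^r\cong\La[1/6]^r$ for all $r\geq r_0$.
\end{prop}

\begin{proof}
Write $R=\La[1/6]$ and $Q'=Q[1/2]$. Since $\varepsilon f=f$, the module $fR$ is a summand of $Q'$. By Lemma \ref{full}, $Q'$ is a generator, so $Q'^{\,m}\cong R^3\oplus T$ for some $m$ and $T$. Repeated use of Proposition \ref{Q} gives $Q'^{\,j}\oplus R^3\cong R^{j+3}$ for every $j$. If $r\geq m+3$ then
$$Q'^{\,r}\cong Q'^{\,r-m}\oplus R^3\oplus T\cong R^{r-m}\oplus R^3\oplus T\cong R^{r-m}\oplus Q'^{\,m}\cong R^r .\qedhere$$
\end{proof}

We can now glue copies of $Q$ to a free module over $\La[1/2]$.

\begin{thm}\label{descent}
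There is an integer $n_0\geq 1$ such that, for each $n\geq n_0$, there is a stably free $\La$ module $P_n$ of rank $n$ with
$$P_n[1/3]\cong Q^n\qquad\text{and}\qquad P_n[1/2]\cong\La[1/2]^n .$$
\end{thm}

\begin{proof}
The set of positive integers $n$ for which $P_n$ exists is closed under addition. It is therefore enough to treat $n=jr$ with $j\geq2$ and $r\geq r_0$, since these integers have no common divisor.

Consider pairs of isomorphisms
$$\alpha\colon Q^n\oplus\La[1/3]^k\lr\La[1/3]^{n+k},\qquad \beta\colon\La[1/6]^n\lr Q[1/2]^n,$$
with $k$ arbitrary. Each pair determines a matrix
$$\theta=\alpha\circ(\beta\oplus1)\in GL_{n+k}(\La[1/6]).$$
We claim that $\theta$ may be made a product of elementary matrices.

By Propositions \ref{Q} and \ref{free} there is such a pair for $Q^r$ with $k=3$. Let $\theta_0\in GL_{r+3}(\La[1/6])$ be its matrix. The direct sum of $j$ copies, with the summands reordered, is a pair for $Q^n$ whose matrix has class $j[\theta_0]$ in $K_1(\La[1/6])$. Since $n\geq r+3$, we may replace $\beta$ by $\beta\circ(\theta_0^{-j}\oplus1)$. The class of $\theta$ is now zero, so after increasing $k$ the matrix $\theta$ is a product of elementary matrices \cite[\S3]{Milnor}.

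Write $\theta=\theta_1\theta_2$ as in Lemma \ref{split}, and replace $\alpha$ by $\theta_1^{-1}\alpha$. Then $\theta=\theta_2$ lies in $GL_{n+k}(\La[1/2])$. With $\mathrm{pr}$ denoting projection to the last $k$ coordinates, put
$$\rho=\mathrm{pr}\circ\alpha^{-1}\colon\La[1/3]^{n+k}\lr\La[1/3]^k .$$
This is surjective, with kernel isomorphic to $Q^n$. Over $\La[1/6]$ we have $\rho=\mathrm{pr}\circ\theta_2^{-1}$. So the matrix of $\rho$ also has entries in $\La[1/2]$, and over that ring it is surjective with free kernel of rank $n$.

Since $\La[1/2]\cap\La[1/3]=\La$, this matrix defines a homomorphism $\La^{n+k}\to\La^k$. Its cokernel vanishes after inverting $2$ and after inverting $3$, and so is zero. We take $P_n$ to be its kernel.
\end{proof}

\begin{prop}\label{trace}
The ideal $\tau=\tau(P_n)$ is independent of $n$. We have $P_n\otimes_\La W=0$ and $\tau W=0$, and $1-\zeta$ is a unit in the ring $L=\La/\tau$.
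\end{prop}

\begin{proof}
By (iii) of Section 2, $\tau[1/3]=\tau(Q)$ and $\tau[1/2]=\La[1/2]$, and these two localisations determine $\tau$. As $3$ acts invertibly on $W$, we have $P_n\otimes_\La W=Q^n\otimes_\La W=0$. Then $\tau W=0$ by (i).

Since $\tau$ contains a power of $2$, the integer $3$ is a unit in $L$, and so $L=\La[1/3]/\tau(Q)$. Now $\tau(Q)$ contains $\varepsilon$, and hence contains $\varepsilon e_{\langle\zeta\rangle}=e_{\langle\zeta\rangle}$. Thus $1+\zeta+\zeta^2=0$ in $L$, and $(1-\zeta)(1-\zeta^2)=3$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $K$ to be trivial and $P=P_n$. Every direct sum of copies of $P$ vanishes on tensoring with $W$, whereas a non-zero free module does not.
\end{proof}

\section{The D(2) problem for $G\times K$}

By Lemma \ref{central} and Proposition \ref{trace},
\begin{equation}\label{acyclic}
H_i(\Gamma;L)=0\quad\text{and}\quad H_i(\Gamma;W)=0\qquad\text{for all }i .
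\end{equation}
We shall attach 3--cells to a presentation complex so as to kill its second homology with coefficients in $W$. The modules $P_n$ will make the new boundary map split injective.

\begin{lem}\label{start}
There is a finite 2--complex $Y$ with fundamental group $\Gamma$ such that $H_2(Y;L)$ is a free $L$ module of rank $b=\chi(Y)$, and is a direct summand of $C_2(\widetilde Y)\otimes_\La L$. Moreover $H_2(Y;W)=H_2(Y;L)\otimes_LW$.
\end{lem}

\begin{proof}
Let $Y_0$ be the complex of a presentation of $\Gamma$ with $d$ generators and $m$ relations. By \eqref{acyclic} the sequence of $L$ modules
$$0\lr H_2(Y_0;L)\lr L^m\lr L^d\lr L\lr0$$
is exact. It therefore splits, and $H_2(Y_0;L)\oplus L^d\cong L^{m+1}$. Let $Y$ be the wedge of $Y_0$ with $d$ two--spheres. Then $H_2(Y;L)\cong L^{m+1}$ and $\chi(Y)=m+1$. The corresponding sequence for $Y$ is split exact as well, so it remains exact on tensoring with the $L$ module $W$.
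\end{proof}

\begin{proof}[Proof of Theorem A]
Take $Y$ as in Lemma \ref{start}, and write $C_2=C_2(\widetilde Y)$. We regard $\pi_2(Y)$ as the submodule of cycles in $C_2$. Choose an $L$--linear map $C_2\otimes_\La L\to L^b$ which restricts to an isomorphism on $H_2(Y;L)$. Since $C_2$ is free, it lifts to a homomorphism
$$\varphi\colon C_2\lr\La^b .$$
By Lemma \ref{start}, $\varphi$ also induces an isomorphism $H_2(Y;W)\to W^b$.

By \eqref{hopf} and \eqref{acyclic}, the map $\pi_2(Y)\otimes_\La L\to H_2(Y;L)$ is onto. The finitely generated module
$$C=\La^b/\varphi(\pi_2(Y))$$
therefore satisfies $C\otimes_\La L=0$, that is, $C=C\tau$. By (ii) of Section 2, $C$ is a quotient of $P_{n_0}^{\,j}$ for some $j$.

Let $n\geq(j+1)n_0$, and put
$$P=P_{n_0}^{\,j}\oplus P_{n-jn_0}.$$
This module is stably free of rank $n$, satisfies $P\otimes_\La W=0$, and maps onto $C$. As $P$ is projective, there is a homomorphism $\psi\colon P\to\La^b$ such that
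\begin{equation}\label{onto}
\varphi(\pi_2(Y))+\psi(P)=\La^b .
\end{equation}

Choose $k$ and an isomorphism $\La^{n+k}\cong P\oplus\La^k$, and let $Y'$ be the wedge of $Y$ with $n+k$ two--spheres. Then
$$C_2(\widetilde{Y'})=C_2\oplus P\oplus\La^k,\qquad \pi_2(Y')=\pi_2(Y)\oplus P\oplus\La^k .$$
Define
$$\Phi\colon C_2(\widetilde{Y'})\lr\La^b\oplus\La^k,\qquad \Phi(u,v,w)=(\varphi(u)+\psi(v),\,w).$$
This map has two properties.
\begin{itemize}
\item[(a)] Its restriction to $\pi_2(Y')$ is surjective, by \eqref{onto}.
\item[(b)] It induces an isomorphism $H_2(Y';W)\to W^{b+k}$. Indeed $P\otimes_\La W=0$, so that $H_2(Y';W)=H_2(Y;W)\oplus W^k$.
\end{itemize}

By (a) there is a homomorphism $\sigma\colon\La^{b+k}\to\pi_2(Y')$ with $\Phi\sigma=1$. Let $X_n$ be obtained from $Y'$ by attaching $b+k$ three--cells along the images under $\sigma$ of a basis. Then $\pi_1(X_n)=\Gamma$, and the boundary map $\partial_3$ of $\widetilde X_n$ is $\sigma$, which has the left inverse $\Phi$. So $X_n$ is a D(2) complex, and
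$$\chi(X_n)=b+(n+k)-(b+k)=n .$$
By (b), the map $\sigma\otimes1\colon W^{b+k}\to H_2(Y';W)$ is a right inverse of an isomorphism, and so is onto. Hence $H_2(X_n;W)=0$.

By \eqref{hopf} and \eqref{acyclic}, every connected complex $Z$ with fundamental group $\Gamma$ satisfies
$$\pi_2(Z)\otimes_\La W\cong H_2(Z;W).$$
This group is zero for $Z=X_n$. By Proposition \ref{obstruct} it is non-zero whenever $Z$ is a 2--complex, however $\pi_1(Z)$ is identified with $\Gamma$. Thus $\pi_2(X_n)$ is not the second homotopy module of a 2--complex with fundamental group $\Gamma$. In particular $X_n$ is not homotopy equivalent to a 2--complex.
\end{proof}

The proof shows that $\pi_2(X_n)\oplus\La^{b+k}\cong\pi_2(Y)\oplus\La^{n+k}$. So the stable class of $\pi_2(Y)$ contains non-realisable modules at every sufficiently high level. None of them has a non-zero free summand, which is why the reduction to the minimal level used in \cite[Proposition 2.1]{Edwards} is not available.

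\section{Efficient groups}

The idea of making a group efficient by multiplying it by an elementary abelian group is due to Harlander \cite{Harlander}. For the group $G$ a short direct argument is possible. Write $h_i(\Gamma)=\dim H_i(\Gamma;\F_3)$.

\begin{prop}\label{eff}
For all large $l$, the group $\Gamma=G\times C_3^{\,l}$ has a presentation with $h_1(\Gamma)$ generators and $h_2(\Gamma)$ relations.
\end{prop}

\begin{proof}
Choose generators $u$ and $v$ of $A_5$, of orders $2$ and $5$. The six elements $ux$, $vy$, $t_1,\dots,t_4$ generate $G$. Indeed $u$ and $x$ are powers of $ux$, while $v$ and $y$ are powers of $vy$, and $\zeta=t_1xt_1^{-1}x^{-1}$. The abelianisation of $G$ is $C_3^2\times\Z^4$, so these six elements form a basis of $H_1(G;\F_3)$.

Write $G=F/N$ accordingly, with $F$ free on $s_1,\dots,s_6$. By Hopf's formula,
$$H_2(G;\F_3)\cong N/[F,N]N^3 .$$
Put $e=h_2(G)$. We may choose normal generators $r_1,\dots,r_m$ of $N$ so that $r_1,\dots,r_e$ give a basis of this quotient and $r_j\in[F,N]N^3$ for $j>e$.

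Suppose that $\binom l2\geq m-e$. Choose $w_{pq}\in\{1,r_{e+1},\dots,r_m\}$, for $1\leq p<q\leq l$, so that every $r_j$ with $j>e$ occurs. Let $\Gamma^*$ be the group with generators $s_1,\dots,s_6,z_1,\dots,z_l$ and relations
$$r_1=\dots=r_e=1,\qquad [s_i,z_p]=1,\qquad z_p^3=1,\qquad [z_p,z_q]=w_{pq}.$$

In $\Gamma^*$ the element $w_{pq}$ is both a word in the $s_i$ and a word in the generators $z_1,\dots,z_l$, so it is central. Consequently $w_{pq}^3=[z_p^3,z_q]=1$. The image of $N$ in $\Gamma^*$ is therefore central and of exponent dividing three, and so $[F,N]N^3$ has trivial image. Thus $r_j=1$ in $\Gamma^*$ for $j>e$, and $\Gamma^*=\Gamma$.

The presentation has $6+l$ generators and $e+6l+l+\binom l2$ relations. By the K\"unneth formula these numbers are $h_1(\Gamma)$ and $h_2(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $X$ is a D(2) complex with fundamental group $\Gamma$, then $H_3(X;\F_3)=0$ and $H_2(X;\F_3)$ maps onto $H_2(\Gamma;\F_3)$. Hence
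$$\chi(X)\geq1-h_1(\Gamma)+h_2(\Gamma).$$
The complex of the presentation in Proposition \ref{eff} attains this bound.

By the universal coefficient theorem,
$$h_2(\Gamma)-h_1(\Gamma)\leq d(H_2(\Gamma;\Z))-\operatorname{rank}H_1(\Gamma;\Z).$$
The right hand side is a lower bound for the number of relations minus the number of generators in any presentation, so our presentation is efficient. Finally, $\Gamma$ does not have the D(2) property, by Theorem A.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{tower}]
We use two ways of preserving the condition $H_2(-;V)=0$, where coefficients are always pulled back from $Z$.

First, it passes from a 2--complex to any subcomplex, since there are no 3--chains.

Second, it passes from a finite 2--complex $Z'$ to any infinite cyclic cover; this argument goes back to Adams \cite{Adams}. Let $\Bbbk$ be the ground field. The chain groups of the cover, with coefficients in $V$, are free modules over $\Bbbk[T,T^{-1}]$, and setting $T=1$ recovers the chain complex of $Z'$. A non-zero 2--cycle in the cover, divided by the highest possible power of $T-1$, would reduce to a non-zero 2--cycle of $Z'$.

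Now let $z\in\pi_1(Z)$ have finite order $m$. Up to homotopy equivalence we may assume that $Z$ is a simplicial complex of dimension at most two \cite[Theorem 2C.5]{Hatcher}. Let $M$ be the complex of the presentation $\langle z\mid z^m\rangle$. For a suitable triangulation of $M$ there is a simplicial map $M\to Z$ which takes the generator to $z$.

Consider the simplicial factorisations
$$M\lr Z'\lr Z$$
of this map in which $M\to Z'$ is surjective and $H_2(Z';V)=0$. Each such $Z'$ is finite, connected and of dimension at most two. The image of $M$ in $Z$ provides one factorisation. No $Z'$ has more vertices than $M$, so we may choose $Z'$ with as many vertices as possible.

We claim that $H^1(Z';\Z)=0$. If not, then $Z'$ has a connected infinite cyclic cover, and $M$ lifts to it because $\pi_1(M)$ is finite. By the two remarks above, the image $Z''$ of the lift gives another factorisation. The map $Z''\to Z'$ is surjective, so by maximality it is bijective on vertices, and is therefore an isomorphism. Its inverse is a section of the cover, which is impossible.

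It follows that $\chi(Z')\geq1$. Since $H_2(Z';V)=0$,
$$\dim V\leq\chi(Z')\dim V=\dim H_0(Z';V)-\dim H_1(Z';V)\leq\dim H_0(Z';V).$$
Thus $\pi_1(Z')$ acts trivially on $V$. As $z$ lies in the image of $\pi_1(Z')$, it too acts trivially.
\end{proof}

\begin{proof}[Proof of Lemma \ref{split}]
We use induction on the number of factors. Suppose that $\theta=\theta_1\theta_2$ has the required form, and consider $(1+\lambda\epsilon)\theta$, where $\lambda\in\La[1/6]$ and $\epsilon$ is an off-diagonal matrix unit.

For every $s$ we have $\Z[1/6]=\Z[1/3]+3^s\Z[1/2]$. So we may write $\lambda=\mu+\nu$ with $\mu\in\La[1/3]$ and $\nu\in3^s\La[1/2]$. Then
$$(1+\lambda\epsilon)\,\theta_1\theta_2=\bigl((1+\mu\epsilon)\theta_1\bigr)\cdot\bigl((1+\theta_1^{-1}\nu\epsilon\,\theta_1)\,\theta_2\bigr).$$
The first factor lies in $GL_N(\La[1/3])$. The matrix $\theta_1^{-1}\nu\epsilon\,\theta_1$ has square zero. If $s$ is large enough to clear the denominators of $\theta_1$ and $\theta_1^{-1}$, then its entries lie in $\La[1/2]$. The second factor then lies in $GL_N(\La[1/2])$.
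\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams}
J\,F Adams, \emph{A new proof of a theorem of W\,H Cockcroft}, J. London Math. Soc. 30 (1955) 482--488

\bibitem{Akasaki}
T Akasaki, \emph{Idempotent ideals of integral group rings}, J. Algebra 23 (1972) 343--346

\bibitem{BBMN}
L Bartholdi, M\,R Bridson, R Mikhailov, J Nicholson, \emph{Two-generator presentations with a relation gap}, arXiv:2610.23637

\bibitem{Bergman}
G\,M Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. 200 (1974) 33--88

\bibitem{Brown}
K\,S Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer (1982)

\bibitem{Browning}
W Browning, \emph{Homotopy types of certain finite C.W. complexes with finite fundamental group}, PhD thesis, Cornell University (1978)

\bibitem{Edwards}
T Edwards, \emph{Generalised Swan modules and the D(2) problem}, Algebr. Geom. Topol. 6 (2006) 71--89

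\bibitem{Hambleton}
I Hambleton, \emph{Two remarks on Wall's D2 problem}, Math. Proc. Cambridge Philos. Soc. 167 (2019) 361--368

\bibitem{Harlander}
J Harlander, \emph{Closing the relation gap by direct product stabilization}, J. Algebra 182 (1996) 511--521

\bibitem{Hatcher}
A Hatcher, \emph{Algebraic topology}, Cambridge University Press (2002)

\bibitem{Howie}
J Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981) 165--174

\bibitem{Ivanov}
S\,V Ivanov, \emph{A six-cell counterexample to Wall's D(2) problem and its covers}, arXiv:2612.00660

\bibitem{Johnson}
F\,E\,A Johnson, \emph{Stable modules and the D(2)--problem}, London Math. Soc. Lecture Note Series 301, Cambridge University Press (2003)

\bibitem{Leavitt}
W\,G Leavitt, \emph{The module type of a ring}, Trans. Amer. Math. Soc. 103 (1962) 113--130

\bibitem{Linnell}
P\,A Linnell, \emph{Nonfree projective modules for integral group rings}, Bull. London Math. Soc. 14 (1982) 124--126

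\bibitem{Mannan}
W\,H Mannan, \emph{Realizing algebraic 2-complexes by cell complexes}, Math. Proc. Cambridge Philos. Soc. 146 (2009) 671--673

\bibitem{Milnor}
J Milnor, \emph{Introduction to algebraic $K$--theory}, Princeton University Press (1971)

\bibitem{Nicholson}
J Nicholson, \emph{Stably free modules and the unstable classification of 2-complexes}, arXiv:2108.02220

\bibitem{OpenAI}
OpenAI, \emph{A counterexample to Wall's D(2) problem}, preprint (6 October 2026), github.com/openai/math

\bibitem{Quillen}
D Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976) 167--171

\bibitem{Serre}
J-P Serre, \emph{Trees}, Springer (1980)

\bibitem{Swan}
R\,G Swan, \emph{Induced representations and projective modules}, Ann. of Math. (2) 71 (1960) 552--578

\bibitem{Wall}
C\,T\,C Wall, \emph{Finiteness conditions for CW--complexes}, Ann. of Math. (2) 81 (1965) 56--69

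\end{thebibliography}

\end{document}
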